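\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\newtheorem{ass}{Assumption}[section]
\numberwithin{equation}{section}
\newcommand{\M}{\mathcal M}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\ep}{\varepsilon}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Damping on a hypersurface]{Uniform stabilization of the wave equation on compact manifolds by a damping concentrated on a hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the wave equation with singular internal damping
\[
u_{tt}-\Delta u+u_t\,\delta_\Sigma=0\quad\text{on }\M\times\,]0,\infty[,
\]
where $\M$ is a compact Riemannian manifold of dimension $n\ge2$, with or without boundary, and $\Sigma$ is an interior hypersurface. We prove that an open set contains a hypersurface which makes the energy decay exponentially if and only if it satisfies the geometric control condition. The hypersurface is a finite union of disjoint spheres, of any prescribed finite regularity.

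The same hypersurface satisfies $\|\varphi\|_{L^2(\M)}\le C\|\varphi\|_{L^2(\Sigma)}$ for every eigenfunction $\varphi$ of the Laplacian, with $C$ independent of the eigenvalue. In particular, every closed manifold of dimension at least two contains a hypersurface with both properties.
\end{abstract}
\maketitle

\section{Introduction}

Let $(\M,\mathbf g)$ be a smooth compact connected Riemannian manifold of dimension $n\ge2$, and let $\Delta$ be its Laplace--Beltrami operator. Given a compact hypersurface $\Sigma$ in the interior of $\M$, we write $\delta_\Sigma$ for its surface measure. Our subject is the decay of the energy for the problem
\begin{equation}\label{pb}
\left\{
\begin{array}{ll}
u_{tt}-\Delta u+u_t\,\delta_\Sigma=0&\text{on }\M\times\,]0,\infty[,\\
u=0&\text{on }\partial\M\times\,]0,\infty[,\\
u(0)=u^0,\quad u_t(0)=u^1,
\end{array}\right.
\end{equation}
where $\partial\M$ may be empty.

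The dissipation in \eqref{pb} acts on a set of measure zero, and it does not see a wave which vanishes there. This leads to two questions. \emph{Can $\Sigma$ be chosen so that the energy decays uniformly?} \emph{Is there even a hypersurface on which no normalized eigenfunction is small?}

For a string with fixed ends both answers are negative: by Dirichlet's approximation theorem, $\sin jx$ can be made simultaneously small at any finite set of points. Problem \eqref{pb} in plane domains was studied by Jaffard, Tucsnak and Zuazua \cite{JTZ}, which is the work closest to ours. They proved that for a generic interior curve each solution tends to zero, and that in a strictly convex domain no interior curve gives uniform decay. To our knowledge it has remained open whether uniform decay can occur in other geometries.

The second question belongs to the restriction theory of eigenfunctions. Bourgain and Rudnick \cite{BR} obtained a uniform lower bound at high frequency for curved analytic hypersurfaces in the flat tori of dimensions two and three. Ghosh, Reznikov and Sarnak \cite{GRS} obtained lower bounds on special curves of the modular surface. Both works are arithmetic. On general manifolds the bounds of Toth and Zelditch \cite{TZ} concern subsequences of eigenfunctions. Those of Galkowski and Zelditch \cite{GZ}, on negatively curved surfaces, involve the normal derivative as well as the trace.

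For a damping distributed on an open set, uniform decay follows from the geometric control condition of Bardos, Lebeau and Rauch \cite{BLR}. Cavalcanti, Domingos Cavalcanti, Fukuoka and Soriano \cite{CDFS} showed that on any closed surface in $\R^3$ this open set may have arbitrarily small measure. Their idea is to give up a global multiplier. They select small disjoint cells, each carrying a function $f$ with $\operatorname{Hess}f\approx\mathbf g$ and without critical points, and use $\nabla f$ as a multiplier cell by cell.

Our purpose is to answer both questions, starting from that idea. We place finitely many such cells so that every ray runs through one of them, and we let $\Sigma$ consist of $K$ level sets, in each cell, of a small random perturbation $F$ of $f$. Convexity forces each ray to cross all the level sets of some cell transversally. The multiplier $\nabla F$ deals with the rays tangent to $\Sigma$.

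A further difficulty has no counterpart for distributed damping. A wave crossing $\Sigma$ may be cancelled on $\Sigma$ by its mirror image. Invariance properties of defect measures do not exclude this, because the Liouville measure is preserved both by the geodesic flow and by the reflection in $\Sigma$. We prove that the sum of the $K$ interference terms is $O(\sqrt K)$ at all high frequencies, whereas the diagonal terms are of order $K$. The usual matrix concentration inequalities lose a logarithm of the frequency here. We remove this loss by showing that the graph of reflected rays has no small dense part.

Section 2 contains the assumptions and the functional setting. The main result is stated in Section 3 and proved in Section 4.

\section{Statement of the Problem}

Geodesics are parametrized by arc length. Generalized geodesics are understood as in \cite{BLR}; they are the ordinary ones if $\partial\M=\emptyset$.

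\begin{ass}\label{a1}
If $\partial\M\ne\emptyset$, then $\partial\M$ is smooth and no geodesic has a contact of infinite order with it.
\end{ass}

The hypersurface will be sought inside a given open subset $\omega$ of the interior of $\M$.

\begin{ass}\label{a2}
There is $T>0$ such that every generalized geodesic of length $T$ meets $\omega$.
\end{ass}

We write $\|\cdot\|$ and $\|\cdot\|_\Sigma$ for the norms of $L^2(\M)$ and $L^2(\Sigma)$. Let $\mathcal H=H^1_0(\M)\times L^2(\M)$, with squared norm $\|\nabla u\|^2+\|w\|^2$. If $\partial\M=\emptyset$, the first component is taken modulo constants. Problem \eqref{pb} is the evolution equation associated with
\[
\mathcal A(u,w)=(w,\Delta u-w\delta_\Sigma),\qquad
D(\mathcal A)=\{(u,w)\in\mathcal H:\ w\in H_0^1,\ \Delta u-w\delta_\Sigma\in L^2\}.
\]
We have $\operatorname{Re}\langle\mathcal A(u,w),(u,w)\rangle=-\|w\|_\Sigma^2$, and $I-\mathcal A$ is onto by the Lax--Milgram lemma. The resolvent is compact, since the maps from $H^1$ to $L^2(\M)$ and to $L^2(\Sigma)$ are compact. Thus \eqref{pb} generates a contraction semigroup on $\mathcal H$, and the energy
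\[
E(t)=\frac12\int_\M\big(|u_t|^2+|\nabla u|^2\big)\,d\M
\]
satisfies
\[
E(t_2)-E(t_1)=-\int_{t_1}^{t_2}\|u_t\|_\Sigma^2\,dt .
\]

\section{Main Result}

\begin{theorem}\label{main}
Let $n\ge2$, let Assumptions \ref{a1} and \ref{a2} hold, and let $N\ge1$ be an integer. There exist a hypersurface $\Sigma\subset\omega$, which is a finite union of disjoint embedded spheres of class $C^N$, and constants $C,\gamma>0$ such that:
\begin{itemize}
\item[(i)] every solution of \eqref{pb} with data in $\mathcal H$ satisfies
\[
E(t)\le Ce^{-\gamma t}E(0),\qquad t\ge0;
\]
\item[(ii)] every eigenfunction $\varphi\in H_0^1(\M)$ of $\Delta$ satisfies $\|\varphi\|\le C\|\varphi\|_\Sigma$.
\end{itemize}
Conversely, under Assumption \ref{a1}, if (i) holds for some compact $C^1$ hypersurface $\Sigma\subset\omega$, then $\omega$ satisfies Assumption \ref{a2}.
\end{theorem}

\begin{remark}\rm
If $\partial\M=\emptyset$ we may take $\omega=\M$, so no hypothesis is needed. If $\partial\M\neq\emptyset$, a stabilizing interior hypersurface exists if and only if the generalized geodesics contained in $\partial\M$ have bounded length. For a bounded plane domain satisfying Assumption \ref{a1}, this means that \emph{the outer boundary is not convex}. Indeed, a ray can glide forever along a convex outer boundary, and it cannot glide through a point of strict concavity. Thus, for finite systems of curves, the obstruction found in \cite{JTZ} is the only one.
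\end{remark}

\begin{remark}\rm
The construction is probabilistic, and the number of spheres depends on $N$. We do not know whether $\Sigma$ can be taken of class $C^\infty$.
\end{remark}

\section{Proof of Main result}

\subsection{Preliminaries}

For $0<h\le1$ we set
\[
P=-h^2\Delta-1,\qquad p=|\xi|^2-1,\qquad [u]^2=\|u\|^2+h^{-2}\|Pu\|^2,
\]
the last for $u\in H^2\cap H^1_0$. We use the semiclassical calculus of \cite{Z}. With $\|w\|_{H^1_h}=\|w\|+\|h\nabla w\|$, the trace inequality reads
\begin{equation}\label{tr}
\|w\|_\Sigma\le Ch^{-1/2}\|w\|_{H^1_h}.
\end{equation}

Let $F$ be a $C^N$ function without critical points. Put $y=F$, and transport coordinates $x'$ from one level set along the flow of $\nabla F/|\nabla F|^2$. In these \emph{adapted coordinates} $\mathbf g=\alpha^2dy^2+\mathbf g_y$, where $\alpha=1/|\nabla F|$. Let $(\eta,\xi')$ be the dual variables. Then $\langle\xi,dF\rangle=\eta/\alpha^2$ and, where $|\xi'|<1$,
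\begin{equation}\label{fac}
p=\alpha^{-2}(\eta-q)(\eta+q),\qquad q=\alpha\sqrt{1-|\xi'|^2}.
\end{equation}
A \emph{tangential operator} is an operator $\beta(y,x',hD_{x'})$ with compactly supported symbol.

In adapted coordinates the metric is only of class $C^{N-2}$. We use the calculus in these coordinates only for symbols independent of $h$, and only up to remainders $O(h^2)$. The formulas involved, and their constants, require a number of derivatives which depends on $n$ alone. It suffices to prove Theorem \ref{main} for large $N$, so we assume that $N$ is large enough for this purpose and that $N\ge2n+10$.

The main task is to exclude sequences $h\to0$, $v=v_h\in H^1_0(\M)$, such that
\begin{equation}\label{bad}
\|v\|=1,\qquad Pv=hr+hg\,\delta_\Sigma,\qquad \|r\|+\|g\|_\Sigma+\|v\|_\Sigma\to0 .
\end{equation}
Pairing the equation with $v$ gives $\|h\nabla v\|\to1$. By \eqref{tr}, $Pv\to0$ in the dual of $H^1_h$. Hence a subsequence has a semiclassical measure $\mu$, which is a probability measure on $\{|\xi|=1\}$. We need the following known result \cite{GL,L,BL}: \emph{under Assumption \ref{a1}, $\mu$ is locally invariant under the generalized geodesic flow over every relatively open subset of $\M$ on which $Pv=o(h)$ in $L^2$.} As usual, reflected covectors are identified over $\partial\M$. For \eqref{bad} this gives the invariance away from $\Sigma$.

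\subsection{An identity}

\begin{proposition}\label{inv}
Let $\Sigma$ be a closed interior hypersurface of class $C^N$. The measure $\mu$ of a sequence \eqref{bad} is invariant under the generalized geodesic flow of $\M$.
\end{proposition}

\begin{proof}
We work in adapted coordinates on a neighborhood in which $\Sigma=\{y=0\}$. Let $B$ be a tangential operator with real symbol $\beta$ supported over this neighborhood, and put $w=Bv$. Let $G$ be a self-adjoint tangential operator with symbol $\alpha^2(1-|\xi'|^2)$ near $\supp\beta$. For $y\ne0$ we have $h^2\partial_y^2w+Gw=hr_1$, with $r_1$ bounded in $L^2$. The multiplier $\partial_yw=\alpha^2\nabla F\cdot\nabla w$ gives the identity
\begin{equation}\label{id}
\frac d{dy}\Big(\|h\partial_yw\|^2_{L^2_{x'}}+\langle Gw,w\rangle\Big)
=2\operatorname{Re}\langle r_1,h\partial_yw\rangle+\langle(\partial_yG)w,w\rangle .
\end{equation}
The right side is bounded in $L^1_y$, and $w$ has compact support. Integrating on each side of $\Sigma$, we get $\|h\partial_yw(y)\|_{L^2_{x'}}\le C(1+\|w(y)\|_{L^2_{x'}})$. Since $w(0)$ is bounded by \eqref{bad}, Gronwall's lemma yields, for every $L>0$,
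\begin{equation}\label{near}
\sup_{|y|\le Lh}\|w(y)\|_{L^2_{x'}}\le C_L .
\end{equation}

Let $\chi$ be a real Schwartz function whose Fourier transform has compact support, and put $A=\chi(hD_y)B$. By \eqref{near}, $\|Av\|_\Sigma$ is bounded. So is $\|A^*v\|_\Sigma$, by \eqref{tr}, because $A^*-A=O(h)$ from $L^2$ to $H^1_h$. Therefore
\[
h^{-1}\langle[P,A]v,v\rangle=\langle Av,r+g\delta_\Sigma\rangle-\langle r+g\delta_\Sigma,A^*v\rangle\to0,
\]
that is, $\int H_p(\beta\chi)\,d\mu=0$. Finite sums of symbols $\beta(y,x',\xi')\chi(\eta)$ approximate any test symbol in $C^1$ near the compact set $\supp\mu$. So $\mu$ is also invariant near $\Sigma$.
\end{proof}

\subsection{Construction of the cells and of the hypersurface}

\begin{lemma}\label{cells}
For small $\rho>0$ there are disjoint balls $V_i=B(p_i,5\rho)\Subset\omega$, $1\le i\le I$, and $T'>0$, such that every generalized geodesic of length $T'$ passes within distance $2\rho$ of some $p_i$.
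\end{lemma}

\begin{proof}
The generalized geodesics of length $T$ form a compact family, so they all meet one compact set $\omega_0\subset\omega$. Fix $s>0$ such that the $2s$-neighborhood of $\omega_0$ lies in $\omega$ and the geodesic segments of length $s$ issued from $\omega_0$ are minimizing. Choose $O(\rho^{-2n})$ of these segments such that every other one stays within distance $\rho$ of a chosen one.

Take a maximal $\rho$-separated subset of the closed $s$-neighborhood of $\omega_0$. Mark its points independently with probability $1/2$. Retain the marked points which have no other marked point within distance $10\rho$. Each point is retained with probability at least $c'>0$, independent of $\rho$. Each chosen segment passes within distance $\rho$ of at least $c''/\rho$ points of the set which are more than $20\rho$ apart, and these are retained independently. The probability that, for some chosen segment, none is retained is at most $C\rho^{-2n}(1-c')^{c''/\rho}<1$. In any other outcome the retained points serve as the $p_i$, with $T'=T+s$.
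\end{proof}

Fix $\rho$ so small that the balls are strongly convex and that
\[
f_i=\rho^{-2}\dist(p_i,\cdot)^2\quad\text{satisfies}\quad\operatorname{Hess}f_i\ge\rho^{-2}\mathbf g\quad\text{on }V_i .
\]
The only critical point of $f_i$ is $p_i$. Put $c=1/(8\rho)$ and
\[
\mathcal O_i=\{(x,\xi):\ x\in V_i,\ 9.2<f_i<9.8,\ |\xi|=1,\ \langle\xi,df_i\rangle>5c\}.
\]
A geodesic starting in $\{f_i\le4\}$ reaches $\{f_i=16\}$ within time $6\rho$. By convexity, the derivative of $f_i$ along it is at least $5/(6\rho)>5c$ while $9\le f_i\le10$. Hence every generalized geodesic of length $T'+6\rho$ spends a time bounded below in $\bigcup_i\mathcal O_i$. Averaging in time, we find $c_0>0$ such that
\begin{equation}\label{low}
\sum_i\mu(\mathcal O_i)\ge c_0\quad\text{for every invariant probability measure $\mu$ on }\{|\xi|=1\}.
\end{equation}

We now work in one cell, in normal coordinates, and omit the index $i$. Set
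\[
\Lambda=4(n+1)(N+1),\qquad D=320\,n\,5^n\Lambda^3,\qquad \ep_j=\ep_0^{\Lambda^j}.
\]
Let $\psi\in C_c^\infty(]-2,2[^n)$ be equal to $1$ on $[-1,1]^n$. Define
\begin{equation}\label{F}
F(x)=f(x)+\sum_{j\ge0}\ep_j^{N+1}\sum_{b\in\ep_j\mathbb Z^n}
\psi\Big(\frac{x-b}{\ep_j}\Big)\Big(\tau^0_{j,b}+\sum_{l=1}^n\tau^l_{j,b}\frac{x_l-b_l}{\ep_j}\Big),
\end{equation}
where the $\tau^l_{j,b}$ are independent random variables with a common smooth density supported in $[-1,1]$. We call $j$ their \emph{generation}. For every outcome, $\|F-f\|_{C^N}\le C\ep_0$. We fix $\ep_0$ small, in terms of the cell and of $N$ only. In particular, the level sets $\{F=t\}$, $7\le t\le12$, are $C^N$ spheres. Put
\[
\sigma_t=|\nabla F|^{-1}\delta_{\{F=t\}},\qquad t_k=9+\frac kK,\qquad\sigma=\sum_{k=1}^K\sigma_{t_k},
\]
and let $\Sigma_K$ be the union, over all the cells, of the spheres $\{F=t_k\}$, $1\le k\le K$. The integer $K\ge D$ will be chosen last. From now on, constants denoted by $C$ do not depend on $K$, on $h$ or on the outcome, while $C_K$ may depend on $K$.

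We separate outgoing and incoming waves by means of the sets
\[
\mathcal K_\pm=\{8\le f\le11,\ \big||\xi|-1\big|\le c_1,\ \pm\langle\xi,df\rangle\ge c\}.
\]
For $c_1$ and $\ep_0$ small, $\pm\eta$ and $1-|\xi'|^2$ have positive lower bounds on $\mathcal K_\pm$, in the coordinates adapted to $F$. Let $Q$ be a self-adjoint tangential operator with symbol $q$ near the projection of $\mathcal K_+\cup\mathcal K_-$. In the original coordinates, fix real smooth symbols $a_\pm,\tilde a_\pm$ supported in the interior of $\mathcal K_\pm$, such that $\tilde a_\pm=1$ near $\supp a_\pm$ and
\[
a_\pm=1\quad\text{near }\{8.5\le f\le10.5,\ |\xi|=1,\ \pm\langle\xi,df\rangle\ge2c\}.
\]
Let $A_\pm,\tilde A_\pm$ be their standard quantizations, composed on the right with a cut-off equal to $1$ on $\{f\le16\}$. These operators are not random.

\begin{lemma}\label{trace}
Let $w$ be one of $A_\pm u$, $\tilde A_\pm u$, and let $e(t)=\int|w|^2d\sigma_t$. Then
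\[
e(t)\le C[u]^2,\qquad|e(t)-e(s)|\le C|t-s|^{1/2}[u]^2 .
\]
\end{lemma}

\begin{proof}
By \eqref{fac}, $\eta\mp q=\alpha^2p/(\eta\pm q)$ on $\mathcal K_\pm$. Hence $(hD_y\mp Q)w=hr_2$ with $\|r_2\|\le C[u]$. Since $Q$ is symmetric in $L^2(\sigma_t)$ up to $O(h)$,
\[
|e'(t)|\le Ce(t)^{1/2}\big(\|r_2\|_{L^2(\sigma_t)}+e(t)^{1/2}\big).
\]
As $e$ has compact support and $\int e\,dt=\|w\|^2$, both bounds follow from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Reflected rays do not form small webs}

In this subsection geodesics are segments in the cell. A nonempty finite set $W\subset\{7\le f\le12\}$ is called an \emph{$\ep$-web} if to each $x\in W$ one can attach an index $k(x)$ and two geodesics $\gamma_x^\pm$ such that:
\begin{itemize}
\item[(a)] $|F(x)-t_{k(x)}|\le\ep$ and $|\gamma_x^\pm(0)-x|\le\ep$;
\item[(b)] the vector $\nu_x=\dot\gamma_x^+(0)-\dot\gamma_x^-(0)$ satisfies $df_x(\nu_x)\ge c$ and lies within distance $\ep$ of the line $\R\nabla F(x)$;
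\item[(c)] each of $\gamma_x^+,\gamma_x^-$ passes within distance $\ep$ of $D$ points of $W$ with distinct indices.
\end{itemize}
Condition (b) says that $\gamma_x^-$ is approximately the mirror image of $\gamma_x^+$. The next lemma is where we need $n\ge2$.

\begin{lemma}\label{web}
Fix $K$. Almost surely, for every $C_1$ and all sufficiently large $J$, there is no $C_1\ep_J$-web with at most $C_1\Lambda^J$ points.
\end{lemma}

\begin{proof}
Let $W$ be such a web, with $J$ large. We show that a small sample of $W$ prescribes the normal to $\Sigma_K$ at many independent places.

\emph{Choice of a scale.} Tile $\R^n$ by cubes of side $\ep_j$ centered on $\ep_j\mathbb Z^n$, and let $n_j$ be the number of cubes which meet $W$. There is $j\in[J/2,J-2]$ with $n_{j+1}\le\Lambda^3n_j$, since otherwise $n_{J-1}\ge\Lambda^{3(J/2-2)}>C_1\Lambda^J$. Put $\ep=\ep_{j+1}$, so that $C_1\ep_J\le\ep$. At least $5^{-n}n_j$ of the $n_j$ cubes have their centers in one class modulo $5\ep_j\mathbb Z^n$. Pick a point of $W$ in each of them, and call the resulting set $W'$.

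\emph{Sampling.} Among the centers of the $n_{j+1}$ cubes of side $\ep$, keep each one independently with probability $20/D$. Let $R$ be the set kept. Points with distinct indices are at least $1/(CK)$ apart, so the $D$ points in (c) lie in distinct cubes. By Chebyshev's inequality, fewer than two of these cubes are kept with probability at most $20/19^2<1/16$. Call $x\in W'$ \emph{good} if two are kept for $\gamma_x^+$ and two for $\gamma_x^-$.

By Markov's inequality, more than half of $W'$ fails to be good with probability at most $1/4$, and $|R|>40n_{j+1}/D$ with probability at most $1/2$. Choose $R$ for which neither happens. By the definition of $D$, the number $s$ of good points satisfies
\[
|R|\le\frac s{4n},\qquad1\le s\le C_1\Lambda^{J}\le\Lambda^{3j}.
\]

\emph{Counting.} We record $R$ and, for each good point $x$, the following data:
\begin{itemize}
\item the index $k(x)$;
\item for each of $\gamma_x^\pm$, the ordered pair of points of $R$ found above;
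\item the point $\tilde x\in\ep\mathbb Z^n$ nearest to $x$;
\item the center $b$ of the cube of side $\ep_j$ which contains $x$.
\end{itemize}
Each pair determines an oriented geodesic, which is within $C_K\ep$ of $\gamma_x^\pm$ in $C^1$. In particular, once the pairs are known there are at most $C_K/\ep$ choices for $(\tilde x,b)$. For large $j$ we have $|R|^4\le\Lambda^{12j}\le\ep^{-1/4}$. So, for given $s$, the number of possible records is at most
\[
(C\ep^{-n})^{s/4n}\,(C_K\ep^{-5/4})^s\le(C_K\ep^{-3/2})^s .
\]

\emph{Probability of a record.} Let $\tilde\nu$ be the difference of the velocities of the two recorded geodesics at their points nearest to $\tilde x$. Its length is bounded below, and (a), (b) imply
\begin{equation}\label{constr}
|F(\tilde x)-t_{k(x)}|\le C_K\ep,\qquad\dist(\nabla F(\tilde x),\R\tilde\nu)\le C_K\ep .
\end{equation}
This confines the bounded vector $(F,dF)(\tilde x)$ to a subset of $\R^{n+1}$ of volume at most $C_K\ep^n$.

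Fix a record, and condition on all the variables in \eqref{F} except those of generation $j$ attached to the $s$ recorded centers $b$. Near $\tilde x$ the bump centered at its own $b$ equals $1$, and the other $s-1$ bumps vanish. Thus the $s$ vectors $(F,dF)(\tilde x)$ are independent, with densities at most $C\ep_j^{-(n+1)(N+1)}=C\ep^{-1/4}$. The probability that all the conditions \eqref{constr} hold is at most $(C_K\ep^{n-1/4})^s$.

Consequently, for large $j$, some record of generation $j$ is realized with probability at most
\[
\sum_{s\ge1}\big(C_K\ep_{j+1}^{\,n-7/4}\big)^s\le 2C_K\ep_{j+1}^{1/4}.
\]
These events do not depend on $C_1$ or $J$. By the Borel--Cantelli lemma only finitely many occur, almost surely. Since $j\ge J/2$, the lemma follows.
\end{proof}

\subsection{A random series of operators}

Consider a finite undirected multigraph. Each edge carries a \emph{label} $b$, which it may share with other edges, and each label has a \emph{color} in $\{1,\dots,K\}$. Suppose that each vertex has at most $C_0$ edges of each color. Given a set $W$ of labels, a vertex is \emph{rich} if it has edges of at least $D$ colors with labels in $W$. A nonempty $W$ is a \emph{core} if each of its elements labels an edge whose two ends are rich.

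The next lemma is related to the work of Bilu and Linial \cite{BiL} on random signings. Graphs indexed by sets, like the one in the proof, are known as Kikuchi graphs \cite{WEM}. The bound on the norm through an orientation can be found in \cite{H}.

\begin{lemma}\label{series}
Let $\mathcal X=\bigoplus_z\mathcal X_z$ be a finite-dimensional Hilbert space, where $z$ runs over the vertices. Let $X_b$ be self-adjoint operators whose $(z,z')$ blocks have norm at most $1$ and vanish unless an edge labeled $b$ joins $z$ and $z'$. Let $\epsilon_b$ be independent uniform signs. If there is no core with at most $(D+1)m$ elements, then
\[
\E\Big\|\sum_b\epsilon_bX_b\Big\|^{2m}\le\dim\mathcal X\,\big(3C_0\sqrt{DK}\big)^{2m}.
\]
\end{lemma}

\begin{proof}
Put $X=\sum\epsilon_bX_b$. The left side is at most $\sum_e\E\|X^me\|^2$, where $e$ runs over an orthonormal basis. Expand functions of the signs in the orthonormal basis $\prod_{b\in S}\epsilon_b$. The vectors $e,Xe,\dots,X^me$ involve only sets with $|S|\le m$. Let $\Gamma$ be the multigraph with vertices $(z,S)$, $|S|\le m$, in which every edge $(z,b,z')$ joins $(z,S)$ to $(z',S\triangle\{b\})$. Bounding each block by its norm, we see that it suffices to bound the norm of the adjacency matrix of $\Gamma$ by $3C_0\sqrt{DK}$.

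Let $\Gamma_s$ be the part of $\Gamma$ between the \emph{upper} vertices, with $|S|=s$, and the \emph{lower} ones, with $|S|=s-1$. We claim that $\Gamma_s$ has no nonempty subgraph $\Gamma'$ in which every vertex has edges of at least $D$ colors.

Suppose it has. Take an upper vertex $(z_0,S_0)$ of $\Gamma'$, and start with $\mathcal U=\{(z_0,S_0)\}$ and $W=\emptyset$. Repeat the following step as long as some $(z,S)\in\mathcal U$ has an edge in $\Gamma'$ with a label $b\notin W$. At the lower end of this edge, choose $D$ edges of $\Gamma'$ with distinct colors. Add their labels and $b$ to $W$, and add their upper ends to $\mathcal U$.

At every stage, $S\subset S_0\cup W$ for all $(z,S)\in\mathcal U$. The label $b$ in a step belongs to $S$, hence to $S_0\setminus W$. So there are at least one and at most $m$ steps, and $|W|\le(D+1)m$ at the end. At that point the vertices $z$ occurring in $\mathcal U$ are rich, because the process has stopped. The vertices occurring in the lower ends that we used are rich by construction. Each element of $W$ labels an edge between two such vertices. Thus $W$ is a core, which proves the claim.

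By the claim, we can delete the vertices of $\Gamma_s$ one at a time, each having fewer than $D$ colors among its remaining edges. Orient these edges away from the deleted vertex. Doing this for every $s$, we orient $\Gamma$ with out-degrees at most $2C_0D$ and in-degrees at most $C_0K$. The adjacency matrix is then $O+O^{T}$, and $\|O\|\le C_0\sqrt{2DK}$ by Schur's test.
\end{proof}

\subsection{Estimate of the interference term}

\begin{proposition}\label{cross}
There is $C$, independent of $K\ge D$, such that almost surely, for all sufficiently small $h$ with $1/h\in\mathbb N$ and all $u,u'\in H^2\cap H_0^1$,
\[
\Big|\int A_+u\;\overline{A_-u'}\,d\sigma\Big|\le C\sqrt{DK}\,[u]\,[u'] .
\]
\end{proposition}

\begin{proof}
Denote the integral by $\mathcal I(u,u')$. Let $J$ be the largest integer with $\ep_J\ge h^\kappa$, and put $\ep=\ep_J$ and $m=\lceil\log(1/h)\rceil$. Below, $\ep^{-O(1)}$ stands for a power whose exponent depends only on $n$ and $N$. We fix $\kappa>0$ so small that all these powers are at most $h^{-1/4}$. Since $\ep_{J+1}<h^\kappa$,
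\begin{equation}\label{m}
m\le C\Lambda^J .
\end{equation}
A term is called \emph{negligible} if it is $o(1)[u][u']$ as $h\to0$ for fixed $K$, uniformly in the outcome.

Let $\mathcal E$ be the span of the eigenfunctions of $-\Delta$ with eigenvalue at most $h^{-6}$. By Weyl's law, $\dim\mathcal E\le Ch^{-3n}$. The projection on $\mathcal E$ does not increase $[u]$, and it changes $u$ by $O(h^4)[u]$ in $L^2$. By \eqref{tr} and Lemma \ref{trace}, we may therefore assume that $u,u'\in\mathcal E$.

\smallskip
\emph{Step 1: the mean.} Let $\E_J$ denote the expectation in the variables of generation $J$, the others being fixed. Let $F_*$ be $F$ with generation $J$ removed. Near any point, some bump of generation $J$ equals $1$. Averaging first in its coefficient $\tau^0_{J,b}$, we find $\E_J\sigma=\theta\,d\M$ with $\|\theta\|_{W^{1,\infty}}\le CK\ep^{-2N-2}$. Schur's test gives $\|[\theta,A_+]\|\le Ch\|\theta\|_{W^{1,\infty}}$. Also $A_-^*A_+=O(h^\infty)$. Hence $\E_J\mathcal I$ is negligible.

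\smallskip
\emph{Step 2: tubes.} From $(x,\xi)\in\mathcal K_\pm$, follow the geodesic with direction $\pm\xi$ up to the sphere $\{f=16\}$. By convexity it arrives transversally. Its position and direction on arrival define a smooth map $\zeta_\pm$, with $H_p\zeta_\pm=0$, into a compact manifold of dimension $2n-2$. On this manifold take a smooth partition of unity $(\pi_z)$ at scale $\ep$, with bounded overlap. We use two disjoint copies $Z_\pm$ of its index set. Let $\chi\in C_c^\infty(]-1,1[)$ be equal to $1$ near $0$, and set
\[
a_z=a_\pm\,\chi(p/\ep)\,\pi_z\circ\zeta_\pm,\qquad A_z=\Op(a_z),\qquad z\in Z_\pm .
\]
We discard the $z$ with $a_z=0$. Each derivative of $a_z$ costs a factor $\ep^{-1}\le h^{-\kappa}$, so the calculus of \cite[Chapter 4]{Z} applies. The support of $a_z$ lies within distance $C\ep$ of one geodesic $\ell_z$, lifted to phase space.

Dividing $a_\pm(1-\chi(p/\ep))$ by $p$, we obtain
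\[
\Big\|A_\pm u-\sum_{z\in Z_\pm}A_zu\Big\|_{H^1_h}\le h\,\ep^{-O(1)}[u].
\]
By \eqref{tr}, replacing $A_\pm$ by $\sum A_z$ in $\mathcal I$ produces a negligible error.

Next, $H_pa_z=(H_pa_\pm)\chi(p/\ep)\,\pi_z\circ\zeta_\pm$. Thus $\sum_z a_z^2$ and $\sum_z(H_pa_z)^2$ are bounded symbols of the same class. Moreover $[P,A_z]=-ih\Op(H_pa_z)+O(h^2\ep^{-2})$, and there are $\ep^{-O(1)}$ indices $z$. It follows that
\begin{equation}\label{ao}
\sum_z|u|_z^2\le C[u]^2,\qquad\text{where }|u|_z^2=[A_zu]^2+h\|u\|^2 .
\end{equation}
Since $A_z=\tilde A_\pm A_z+O(h^\infty)$, Lemma \ref{trace} gives
\begin{equation}\label{tz}
\|A_zu\|_{L^2(\sigma_t)}\le C|u|_z .
\end{equation}

\smallskip
\emph{Step 3: the graph.} Let $(\chi_b)$, $b\in\ep\mathbb Z^n$, be a smooth partition of unity at scale $\ep$, with $\supp\chi_b\subset b+[-\ep,\ep]^n$. We must estimate the sum of the forms
\[
\mathcal I_{z,b,z'}(u,u')=\int\chi_b\,A_zu\,\overline{A_{z'}u'}\,d\sigma,\qquad z\in Z_+,\ z'\in Z_- .
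\]
Fix a large constant $L$, independent of $K$. We say that $b$ is a label of color $k$ if $|F_*(b)-t_k|\le L\ep$. For small $h$ the color is unique, and $\chi_b\sigma=\chi_b\sigma_{t_k}$. If $b$ is not a label, then $\chi_b\sigma=0$. We join $z\in Z_+$ and $z'\in Z_-$ by an edge with label $b$ if there are $(x,\xi)\in\supp a_z$ and $(\hat x,\hat\xi)\in\supp a_{z'}$ such that
\[
x,\hat x\in b+[-2\ep,2\ep]^n,\qquad\dist\big(\xi-\hat\xi,\ \R\,dF_*(b)\big)\le L\ep .
\]
This graph does not depend on the variables of generation $J$. It has three properties.

First, the triples which are not edges have a negligible sum. Indeed, cut off $A_zu$ and $A_{z'}u'$ smoothly to $b+[-2\ep,2\ep]^n$. Up to $O(h^\infty)$, they are superpositions of waves $e^{ix\cdot\xi/h}$ and $e^{ix\cdot\hat\xi/h}$, of total masses $Ch^{-n/2}\|u\|$ and $Ch^{-n/2}\|u'\|$. Here $\xi$ and $\hat\xi$ lie within $\ep$ of frequencies occurring in $\supp a_z$ and $\supp a_{z'}$ over this cube. If the triple is not an edge and $L$ is large, the gradient of $x\cdot(\xi-\hat\xi)$ along $\{F=t_k\}\cap\supp\chi_b$ has length at least $\ep$. After $N-2$ integrations by parts,
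\[
|\mathcal I_{z,b,z'}(u,u')|\le Ch^{-n}(h\ep^{-2})^{N-2}\|u\|\|u'\|\le Ch\|u\|\|u'\| .
\]
There are only $\ep^{-O(1)}$ triples.

Second, each vertex has at most $C_0$ edges of each color, with $C_0$ independent of $K$. Take for instance $z\in Z_+$. By convexity, the part of $\ell_z$ on which the derivative of $f$ is at least $c/2$ is an interval. The derivative of $F_*$ is at least $c/4$ there. So the color determines $b$ and $(x,\xi)$ up to $O(\ep)$. We also have $|\xi|,|\hat\xi|=1+O(\ep)$, and the normal components of $\xi$ and $\hat\xi$ have opposite signs and are bounded away from zero. Hence $\hat\xi$ is the mirror image of $\xi$ up to $O(\ep)$. This leaves a bounded number of choices for $z'$.

Third, every core is a $C\ep$-web for $F$. To see this, attach to a label $b$ the geodesics $\ell_z,\ell_{z'}$ of an edge $(z,b,z')$ with rich ends, and use $\|F-F_*\|_{C^1}\le C\ep^N$.

Let $\Omega_h$ be the event that there is no core with at most $(D+1)m$ elements. By the third property, \eqref{m} and Lemma \ref{web}, almost surely $\Omega_h$ holds for all small $h$.

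\smallskip
\emph{Step 4: the fluctuation.} Let $\mathcal X_z$ be $\mathcal E$ with the Hilbert norm $|\cdot|_z$. Then $\mathcal X=\bigoplus\mathcal X_z$ is not random, and $\dim\mathcal X\le h^{-4n}$ for small $h$. Let $X_b$ be the self-adjoint operator on $\mathcal X$ whose blocks represent the forms $\mathcal I_{z,b,z'}$ and their adjoints along the edges labeled $b$, and vanish elsewhere. By \eqref{tz}, these blocks have norm at most $C$. Steps 1--3 and \eqref{ao} give
\begin{equation}\label{red}
|\mathcal I(u,u')|\le\Big(C\Big\|\sum_b(X_b-\E_JX_b)\Big\|+o(1)\Big)[u][u'] .
\end{equation}

Split the labels into the $5^n$ classes modulo $5\ep\mathbb Z^n$. Within a class, the $X_b$ depend on disjoint sets of variables of generation $J$. On $\Omega_h$, the symmetrization inequality \cite[Lemma 6.3]{LT} and Lemma \ref{series} yield, for the sum over one class,
\[
\E_J\Big\|\sum(X_b-\E_JX_b)\Big\|^{2m}
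\le2^{2m}\,\E_J\E_\epsilon\Big\|\sum\epsilon_bX_b\Big\|^{2m}
\le h^{-4n}\big(C\sqrt{DK}\big)^{2m}.
\]
By Markov's inequality, the probability that $\Omega_h$ holds and this sum has norm greater than $e^{2n+1}C\sqrt{DK}$ is at most $h^2$. This is summable over $1/h\in\mathbb N$. The Borel--Cantelli lemma and \eqref{red} complete the proof.
\end{proof}

\subsection{Conclusion of Theorem \ref{main}}

For each $K$ we fix an outcome for which Proposition \ref{cross} holds in every cell.

\begin{proposition}\label{none}
Let $K$ be large enough. Let $\Sigma\supset\Sigma_K$ be a finite union of level sets $\{F_i=t\}$, $9\le t\le10$. Then no sequence satisfies \eqref{bad}.
\end{proposition}

\begin{proof}
Suppose that one does. By Proposition \ref{inv}, its measure $\mu$ satisfies \eqref{low}. Now replace $1/h$ by its integer part. This changes neither $\mu$ nor the form of \eqref{bad}, except that $\|r\|$ is now only bounded by an absolute constant.

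We work in one cell, in adapted coordinates. Choose tangential operators $B,\tilde B$ whose symbols satisfy
\begin{gather*}
\beta=1\text{ on }\{9\le y\le10,\ q\ge4c\alpha^2\},\qquad\tilde\beta=1\text{ near }\supp\beta,\\
\supp\tilde\beta\subset\{8.8<y<10.2,\ q>3c\alpha^2\}.
\end{gather*}
Let $Q'$ be tangential, with symbol $1/q$ near $\supp\tilde\beta$, and put
\[
w_\pm=\tfrac12(1\pm Q'hD_y)Bv .
\]
Then $w_++w_-=Bv$. By \eqref{fac} and \eqref{bad},
\[
(hD_y\mp Q)w_\pm=hr_\pm+h\sum_tg_{t,\pm}(x')\,\delta(y-t),
\]
where $t$ runs over the levels of $\Sigma$, $\|r_\pm\|\le C$, and $g_{t,\pm}\to0$ in $L^2_{x'}$.

We first remove the jumps. Let $\tilde w_\pm$ solve $(hD_y\mp Q)\tilde w_\pm=hr_\pm$ with zero data at $y=8.5$, and put $\hat w_\pm=\tilde B\tilde w_\pm$. As $Q$ is self-adjoint, Duhamel's formula shows that $\tilde w_\pm-w_\pm\to0$ in $L^\infty_yL^2_{x'}$. Furthermore, $\|\hat w_\pm\|\le C$ and $\|(hD_y\mp Q)\hat w_\pm\|\le Ch$.

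Set $u_\pm=\tilde A_\pm\hat w_\pm$. Since $\eta\mp q$ divides $p$ on $\mathcal K_\pm$, we have $[u_\pm]\le C$. Over $\supp\tilde\beta$, the symbol $\eta\mp q$ is elliptic on the support of $1-a_\pm$. Hence $\|A_\pm u_\pm-\hat w_\pm\|_{H^1_h}=O(h)$. Together with \eqref{tr}, this gives
\begin{equation}\label{close}
A_\pm u_\pm-\tilde Bw_\pm\to0\quad\text{in }L^\infty_yL^2_{x'} .
\end{equation}

In particular, $A_+u_++A_-u_--\tilde BBv$, which is continuous in $y$, tends to zero in $L^2(\sigma)$. The operator $\tilde BB$ is tangential and $\|v\|_\Sigma\to0$. Therefore $A_+u_++A_-u_-\to0$ in $L^2(\sigma)$. Expanding the square and using Proposition \ref{cross}, we get
\[
\sum_{k=1}^K\int|A_+u_+|^2\,d\sigma_{t_k}\le C\sqrt{DK}+o(1).
\]
By the coarea formula and the H\"older bound in Lemma \ref{trace},
\[
\int_{\{9<F<10\}}|A_+u_+|^2\,d\M\le C\sqrt{D/K}+CK^{-1/2}+o(1).
\]
The operator $v\mapsto\tilde Bw_+$ has principal symbol $\frac12\beta(1+\eta/q)$, which equals $1$ on $\mathcal O_i$. By \eqref{close} we conclude that $\mu(\mathcal O_i)\le C\sqrt{D/K}$. Summing over the cells, we obtain $c_0\le CI\sqrt{D/K}$. None of $c_0,C,I,D$ depends on $K$ or $\Sigma$, so this is impossible for large $K$.
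\end{proof}

Fix such a $K$. By Proposition \ref{none}, the eigenfunctions which vanish on $\Sigma_K$ belong to finitely many eigenspaces. By unique continuation, no nonzero eigenfunction vanishes on all the spheres $\{F_1=t\}$, $9\le t\le10$. Adding finitely many of these spheres to $\Sigma_K$, we thus obtain a hypersurface $\Sigma\subset\omega$ on which no nonzero eigenfunction vanishes. It is a finite union of disjoint $C^N$ spheres, and Proposition \ref{none} applies to it.

\smallskip
\emph{Proof of (ii).} For large eigenvalues this is Proposition \ref{none} with $r=g=0$. On each of the finitely many remaining eigenspaces, $\|\cdot\|_\Sigma$ is a norm.

\smallskip
\emph{Proof of (i).} By the Gearhart--Pr\"uss theorem \cite{P}, a contraction semigroup on a Hilbert space is exponentially stable if the resolvent of its generator exists and is bounded on $i\R$.

If $\mathcal A(u,w)=i\lambda(u,w)$ with $\lambda\in\R$, then $w=0$ on $\Sigma$ and $-\Delta w=\lambda^2w$. Hence $w=0$ and $\Delta u=0$, so $(u,w)=0$ in $\mathcal H$. As the resolvent is compact, $i\R$ does not meet the spectrum.

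Suppose that the resolvent is unbounded on $i\R$. Up to conjugation, there are $\lambda=1/h\to+\infty$ and unit vectors $(u,w)$ such that
\[
(i\lambda-\mathcal A)(u,w)=(\phi_1,\phi_2)\to0 .
\]
Taking the real part of the scalar product with $(u,w)$ gives $\|w\|_\Sigma\to0$. We choose representatives with $i\lambda u=w+\phi_1$ and $\phi_1\to0$ in $H^1$. Write $\phi_1=\phi'+\phi''$, where $\phi'$ is the spectral projection of $\phi_1$ on $\{-h^2\Delta\le1\}$. Then $v=w+\phi''=i\lambda u-\phi'$ satisfies $\|v\|_\Sigma\to0$ and
\[
Pv=ih\phi_2-\phi''+h^2\Delta\phi'-ihw\,\delta_\Sigma,\qquad
\|\phi''\|+\|h^2\Delta\phi'\|\le2h\|\nabla\phi_1\| .
\]
By Proposition \ref{none}, $\|v\|\to0$. Pairing the equation with $v$, we also get $\|h\nabla v\|\to0$. Hence $\|w\|+\|\nabla u\|\to0$, a contradiction.

\smallskip
\emph{Proof of the converse.} Let $\chi\in C_c^\infty(\omega)$ be equal to $1$ near $\Sigma$. Suppose that a generalized geodesic of length $T$ avoids $\omega$. By \cite{BLR,BG}, there are solutions $u_l$ of the undamped Dirichlet problem, with energy $1$, which tend to zero in $H^1(]0,T[\times\omega')$ for every open $\omega'\Subset\omega$. The standard energy estimate shows that the energy of $\chi u_l$ tends to zero uniformly on $[0,T]$. The function $(1-\chi)u_l$ vanishes near $\Sigma$, so it solves \eqref{pb} up to the source $[\Delta,\chi]u_l$, which tends to zero in $L^2$. Thus the semigroup has norm $1$ at time $T$. If Assumption \ref{a2} fails, this holds for every $T$, and (i) is false. This finishes the proof of Theorem \ref{main}. \qed

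\end{document}
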